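# Elliptic deformations of cusp singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a two-dimensional cusp singularity of any multiplicity, this paper determines the part of the versal deformation over which the fibres keep a non-rational singular point. The reduced base of this part is a union of coordinate subspaces in a space of polynomials, and the singularities of each fibre are read off from the roots. This gives all non-smoothing components of the base space, its singular locus, and the whole reduced base space of every non-smoothable cusp. It also completes the solution of the adjacency problem for cusps and proves a conjecture of Engel and Friedman.

&nbsp;

Looijenga described the versal deformation of a cusp singularity of multiplicity at most 5 [Lo]. For higher multiplicity the base space is singular and often reducible, and work has concentrated on its smoothing components. Gross, Hacking and Keel [G–H–K] and Engel [En] proved Looijenga's criterion for their existence. Engel and Friedman found the adjacent configurations of rational double points [E–F]. Park and Shin classified the smoothing components and described the complement of the discriminant [P–S].

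These results concern fibres with at most rational double points, which are unobstructed. All singular points of the base space, and all its other components, lie in the *elliptic locus*, where the fibre has a non-rational singularity. For a non-smoothable cusp this locus is the whole base. I determine it for every cusp, together with the family over it.

The hypersurface case shows what to expect. Deform the cusp $X_1X_2X_3=\sum X_i^{a_i+1}$ to
$$X_1X_2X_3=X_1f_1(X_1)+X_2f_2(X_2)+X_3f_3(X_3),$$
with $f_i$ monic of degree $a_i$ and of order $c_i\ge1$ at $0$. The origin remains non-rational exactly when $(c_1,c_2,c_3)$ dominates a permutation of $(2,2,2)$, $(1,3,3)$ or $(1,2,5)$. Each of these conditions defines a coordinate subspace. A non-zero root of $f_i$ of multiplicity $m$ then gives an $A_{m-1}$-singularity.

To state the general result, call a sequence of positive integers indexed by $\mathbb Z/n$ a *cycle* of length $n$. Cycles are compared entry by entry. For $n\ge2$, *blowing down* an entry $1$ replaces $(\dots,p,1,q,\dots)$ by $(\dots,p-1,q-1,\dots)$; for $n=2$ this means that $(1,p)$ becomes $(p-2)$. A cycle is *parabolic of degree* $d$ if it can be blown down to the cycle $(2,\dots,2)$ of length $d$. Any cycle $c$ dominating a parabolic one blows down to a cycle $c^\flat$ with all entries at least $2$, see (1.3).

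Every cusp is of the form $X(a)$, where $a$ is the resolution cycle of the dual cusp. Here all $a_i\ge2$, some $a_i\ge3$, and the multiplicity is $\max(n,2)$. I write $X(2,\dots,2)$ for any simple elliptic singularity whose degree is the length of the cycle.

Fix a cusp $X=X(a)$. Let $S$ be the base of its semi-universal deformation, and $S^e\subset S$ the elliptic locus with its reduced structure. Let $\mathbb A$ be the space of tuples $f=(f_1,\dots,f_n)$ of monic polynomials in $T$ with $\deg f_i=a_i$ and $f_i(0)=0$. Its origin is $(T^{a_1},\dots,T^{a_n})$. For each parabolic cycle $k\le a$ put
$$B_k=\{f\in\mathbb A\mid T^{k_i}\text{ divides }f_i\text{ for all }i\},\qquad B=\bigcup_k B_k .$$
These spaces are regarded as germs at the origin.

**Theorem.** *There is a deformation of $X$ over $B$ with the following properties.*

*i) A map $\beta\colon B\to S$ inducing it is an isomorphism onto $S^e$.*

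*ii) Let $f\in B$ and $c_i=\operatorname{ord}_0f_i$. The singularities of the fibre over $f$ are one point of type $X(c^\flat)$ and, for each $i$ and each non-zero root of $f_i$ of multiplicity $m\geq2$, one point of type $A_{m-1}$.*

It follows that the non-smoothing components of $S$ are exactly the $B_k$ of degree $d\ge10$. For $n\geq 10$ there are at most $\binom{2n-10}{n}$ of them, and this bound is attained. The nilpotent structure of $S$ is not determined here.

Wahl constructed elliptic deformations by deforming a partial resolution and blowing down [Wa 1]. According to the introduction of [E–F], Hacking has shown in unpublished work, which I have not seen, that Wahl's list contains all non-rational singularities adjacent to a cusp. That part of (4.1) is therefore his. In the same place Engel and Friedman leave open which rational double points can accompany the non-rational point, and conjecture that they are of type $A$. The Theorem proves this and gives the exact list.

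The model for the statement is the description of the components for cyclic quotients by Kollár and Shepherd-Barron [K–SB], Christophersen [Ch] and Stevens [St 1]. The use of the canonical model comes from [K–SB], and the toric treatment in (1.5) is in the spirit of [Al]. For $k=(2,\dots,2)$, a family with base $B_k$ was given by Stevens [St 2]. He suggested obtaining further deformations by giving the parameters $t_i$ in his equations a pole. He carried this out for $n=6$ and for degenerate cusps, where he also blows down entries $1$. In my notation $t_i=f_i(X_i)/X_i^2$, and the construction below is a weighted form of his glueing of the curves $x_iy_i=t_i$.

The first Section attaches a partial resolution to each parabolic cycle. The second constructs the family and embeds $B$ in $S$. The third shows that there are no other elliptic deformations. The last Section contains the consequences and some examples.

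## 1. Cusps and parabolic cycles

**(1.1)** I recall the toric description of $X(a)$, see [Hi]. Starting from a basis $A_0,A_1$ of a lattice $M$, define $A_i$ for all $i\in\mathbb Z$ by
$$A_{i-1}+A_{i+1}=a_iA_i. \tag{1}$$
The map $\gamma\colon A_i\mapsto A_{i+n}$ is a hyperbolic element of $SL(M)$ with positive eigenvalues. The cones spanned by consecutive $A_i$ fill an open cone $C^*$, bounded by two irrational eigendirections. Let $N$ be the dual lattice and $C\subset N_{\mathbb R}$ the open dual cone.

In the torus with characters $\chi^\mu$, $\mu\in M$, let $D$ be the domain $-\log|x|\in C$. Then $X\setminus0=D/\langle\gamma\rangle$, where $\gamma\chi^\mu=\chi^{\gamma\mu}$. The point $0$ has a basis of neighbourhoods whose inverse images in $D$ are connected Reinhardt domains. A cusp is determined by its resolution graph [La].

A $\gamma$-invariant subdivision of $C$ into rational cones, finitely many modulo $\gamma$, defines a *toroidal* partial resolution $Y\to X$. I regard $Y$ as a germ along its reduced exceptional curve $E$. The invariant two-form of the torus has simple poles along $E$, so $\omega_Y\cong\mathcal O_Y(-E)$. Conversely, a normal modification on which this form has a simple pole along every exceptional curve is toroidal. Indeed, such curves lie on the minimal resolution or arise from it by blowing up nodes only.

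**(1.2) Lemma.** *For toroidal $Y$ every vector field on $X$ lifts to a section of $\Theta_Y(-\log E)$, and $H^1(Y,\Theta_Y(-\log E))=0$.*

*Proof.* The sheaf is locally $\mathcal O_Y\otimes N$ and is compatible with toroidal pull-back. As toric singularities are rational, its cohomology does not depend on $Y$. So take the minimal resolution. The flow of a vector field lifts to it and preserves $E$, which gives the first claim.

The sheaf is $L\oplus L^{-1}$, with $L$ a flat line bundle whose monodromy is an eigenvalue of $\gamma$. Since $\omega_E$ is trivial, $H^1(E,L^{\pm1}(-mE))$ is dual to $H^0(E,L^{\mp1}(mE))$. For $m=0$ this vanishes because $L|_E$ is non-trivial of multidegree zero. For $m>0$ it vanishes because the degree is non-positive on all components and negative on at least one. Now apply the theorem on formal functions. ∎

**(1.3) Lemma.** *i) A cycle $k$ is parabolic if and only if*
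$$r_{i-1}+r_{i+1}=k_ir_i,\qquad i\in\mathbb Z/n,$$
*has a solution in positive integers. There is then a unique such solution with consecutive terms coprime, and the degree is*
$$d=\sum\frac1{r_ir_{i+1}}=3n-\sum k_i .$$

*ii) If $c\ge k$ with $k$ parabolic, then $c$ blows down to a cycle $c^\flat$ with all entries at least $2$. One has $c^\flat=(2,\dots,2)$ if and only if $c=k$. In particular, distinct parabolic cycles are incomparable.*

*Proof.* i) If $k_i=1$, a positive solution has $r_i=r_{i-1}+r_{i+1}$, so $n\geq 2$. Omitting $r_i$ gives a positive solution for the blown down sequence, whose entries are therefore positive. Conversely, one inserts the sum. This step changes neither expression for $d$, nor the greatest common divisor of consecutive terms. If all $k_i\ge2$, a positive solution is convex and periodic, hence constant, and $k=(2,\dots,2)$. Induction on $n$ gives i).

ii) If $c_i=1$, then $k_i=1$. Both cycles can be blown down, and the other entries of $c-k$ do not change. So I may assume that all $c_i\ge2$. If $c=k$, then $c=(2,\dots,2)$ as above. If $c=(2,\dots,2)$, then $r$ is concave, hence constant, and $k=c$. ∎

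I call the $r_i$ the *weights* of $k$.

**(1.4)** Let $k$ be parabolic and let $c\ge k$, $c\neq k$; the main case is $c=a$. Define vectors $A_i$ by (1) with $c$ in place of $a$. They arise from the vectors for $c^\flat$ by inserting sums of neighbours. So they lie, in their natural order, in the cone $C^*$ of the cusp $X(c^\flat)$, and they define the same $\gamma$. In particular this cusp does not depend on the order of blowing down.

Put $e_i=c_i-k_i$. Define a primitive vector $v_i\in N$ by
$$\langle A_i,v_i\rangle=r_i,\qquad\langle A_{i+1},v_i\rangle=r_{i+1}.$$
Let $\nu_i=\det(A_i,\cdot)\in N$, normalised by $\langle A_{i+1},\nu_i\rangle=1$. Evaluation on $A_i$ and $A_{i+1}$ shows that
$$v_{i-1}-v_i=e_ir_i\,\nu_i. \tag{2}$$
As $\langle A_l,\nu_i\rangle$ has the sign of $l-i$, the function $i\mapsto\langle A_l,v_i\rangle$ takes its minimum $r_l$ at $i=l$. Hence all $v_i$ lie in $C$. Furthermore $\det(v_{i-1},v_i)=-e_ir_i^2$, so they turn in one direction. The distinct $v_i$ therefore generate the rays of a $\gamma$-invariant subdivision of $C$. I denote the resulting partial resolution of $X(c^\flat)$ by $Y_k(c)$, and put $Y_k=Y_k(a)$.

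For a cone with primitive generators $v,v'$, let $b\in M$ be the primitive vector with $\langle b,v\rangle=\langle b,v'\rangle=\rho>0$. Call $\rho$ the *height* of the cone, and the lattice length of $v-v'$ its *length*.

**(1.5) Proposition.** *Let $Y$ be a toroidal partial resolution of $X(a)$ such that $-E$ is ample and the height of each cone divides its length. Then $Y=Y_k$ for a parabolic cycle $k\le a$.*

*Proof.* Ampleness means that the function given on each cone by $b/\rho$ is strictly concave. So for a given cone, $b$ takes the value $\rho$ on its generators $v,v'$ and larger values on all other generators of the fan. In particular $b\in C^*$.

Suppose that $b=b'+b''$ with $b',b''\in C^*\cap M$. The values of $b'$ on $v$ and $v'$ lie strictly between $0$ and $\rho$. Their difference is divisible by the length, hence by $\rho$, so they are equal. Then $b'$ is an integral multiple of $b$, which is impossible. Every element of $C^*\cap M$ is a non-negative integral combination of two consecutive $A_i$. Therefore $b$ is one of the $A_i$.

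Consider the function $r(\mu)=\min_v\langle\mu,v\rangle$ on $C^*$, the minimum being taken over the generators of the fan. Between the vectors $b$ of two adjacent cones it is given by their common generator. So on the cone spanned by $A_i,A_{i+1}$ it is given by a single generator $v_i$, and every generator occurs in this way. Put $r_i=r(A_i)$. These integers are positive and periodic, and consecutive ones are coprime because $v_i$ is primitive.

Either $v_{i-1}=v_i$, or these two vectors span a cone with $b=A_i$ and height $r_i$. Thus (2) holds with an integer $e_i$, and $e_i\geq0$ because $v_i$ minimises $A_{i+1}$. Finally
$$r_{i-1}+r_{i+1}=\langle A_{i-1}+A_{i+1},v_{i-1}\rangle-e_ir_i=(a_i-e_i)r_i .$$
So $k=a-e$ is parabolic, and the fan is that of $Y_k$. ∎

## 2. The family

**(2.1)** Away from the singular point the family will be given by the recurrence
$$X_{i-1}X_{i+1}=\varepsilon f_i(X_i),\qquad i\in\mathbb Z, \tag{3}$$
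modulo the shift $X_i\mapsto X_{i+n}$. The constant $\varepsilon=1/8$ only serves to keep the charts apart.

*Construction.* Fix a parabolic $k\le a$ with weights $r_i$. For $f\in B_k$ write $f_i=T^{k_i}p_i$. Let $U_i$ be the quotient of the hypersurface
$$xy=\varepsilon p_i(z^{r_i}),\qquad|x|^{r_i}<2,\quad|y|^{r_i}<2,$$
in $\mathbb C^3\times B_k$ by the group of $r_i$th roots of unity, acting as
$$(x,y,z)\mapsto(\zeta^{-r_{i+1}}x,\ \zeta^{-r_{i-1}}y,\ \zeta z).$$
The action is free outside $x=y=z=0$. I take $z$ and $f$ so close to the origin that $|p_i|<2$. The invariant functions
$$X_{i-1}=yz^{r_{i-1}},\qquad X_i=z^{r_i},\qquad X_{i+1}=xz^{r_{i+1}}$$
satisfy (3). Since $|xy|<1/4$, the subsets $U_i^+=\{|x|^{r_i}>1/2\}$ and $U_i^-=\{|y|^{r_i}>1/2\}$ are disjoint.

Put $w_i=X_{i+1}^{r_i}/X_i^{r_{i+1}}$. Let $s_i$ be a Laurent monomial in $X_i,X_{i+1}$ of weight one, where $X_j$ has weight $r_j$. On $U_i^+$ one has $w_i=x^{r_i}$, and on $U_{i+1}^-$ one has $w_i^{-1}=y^{r_{i+1}}$. On both sets $(w_i,s_i)$ are coordinates relative to $B_k$. They identify each set with a neighbourhood of the annulus $s_i=0$, $1/2<|w_i|<2$. Glue $U_i^+$ to $U_{i+1}^-$ by these coordinates, for $i\in\mathbb Z/n$.

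The result is a flat family $\mathcal Y_k\to B_k$ of normal surfaces $Y_f$. The equations $z=0$ define a divisor $\mathcal E_k$, which is a flat family of compact connected nodal curves $E_f$. I regard $\mathcal Y_k$ as a germ along the central curve.

**(2.2) Lemma.** *The central fibre is $Y_k$. For every $f$ the divisor $-E_f$ has positive degree on each component of $E_f$, and contracting $E_f$ gives a singularity $X(c^\flat)$, where $c_i=\operatorname{ord}_0f_i$.*

*Proof.* Let $R$ be a common multiple of the weights. On $U_i$ the sheaf $\mathcal O(-RE_f)$ is generated by $X_i^{R/r_i}$, and
$$X_{i+1}^{R/r_{i+1}}=w_i^{R/(r_ir_{i+1})}X_i^{R/r_i}.$$
So the circle $|w_i|=1$ contributes $1/(r_ir_{i+1})$ to the degree of $-E_f$ on the component containing it. Every component contains such a circle. This gives the positivity, and $E_f^2=-d$ by (1.3).

If $c=k$, no $p_i(0)$ vanishes. Then $Y_f$ is smooth along $E_f$, which is a cyclic union of annuli, hence an elliptic curve. The contraction is simple elliptic of degree $d$.

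Now let $c\ne k$, and write $p_i=T^{e_i}\tilde p_i$ with $\tilde p_i(0)\ne0$. Move each $\tilde p_i$ to the constant $1$ through polynomials with $0<|\tilde p_i(0)|<2$. The glueing makes sense along this path and gives a locally trivial deformation near the curve $z=0$. So the resolution graph does not change, and it suffices to treat $p_i=T^{e_i}$. This includes the central fibre.

Because $1$ is not an eigenvalue of $\gamma$, the equations $\lambda_{i-1}\lambda_{i+1}=\varepsilon\lambda_i^{c_i}$, which are linear in the logarithms, have a positive periodic solution. Then (3) is solved by $X_i=\lambda_i\chi^{A_i}$. This makes the $i$th chart an open subset of an affine toric surface. The valuation of its boundary is $v_i$ where $x\neq0$, and $v_{i-1}$ where $y\ne0$. The glueing is the toric one, so the surface is $Y_k(c)$. ∎

**(2.3) Proposition.** *The family $\mathcal Y_k$ blows down to a deformation $\mathcal X_k\to B_k$ of $X$, whose fibres have the singularities stated in the Theorem.*

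*Proof.* A family with strictly pseudoconvex special fibre has a $1$-convex representative [Ri]. Let $\pi\colon\mathcal Y_k\to\mathcal X_k$ be its relative Remmert reduction. Near $0$ the fibres of $\pi$ have dimension at most one, so $R^1\pi_*$ is right exact.

The ideal sheaf $\mathcal I$ of $\mathcal E_k$ is flat over $B_k$ and restricts to $\mathcal O_{Y_k}(-E)\cong\omega_{Y_k}$. This sheaf has no $H^1$, by Grauert–Riemenschneider vanishing and the rationality of the singularities of $Y_k$. By Nakayama's lemma $R^1\pi_*\mathcal I=0$ near $0$. Hence $Q\mapsto\pi_*(\mathcal I\otimes Q)$ is exact on coherent $\mathcal O_{B_k}$-modules. So $\pi_*\mathcal I$ is flat and commutes with base change. The quotient $\mathcal O_{\mathcal X_k}/\pi_*\mathcal I$ equals $\pi_*\mathcal O_{\mathcal E_k}=\mathcal O_{B_k}$, and likewise on each fibre. Thus $\mathcal X_k$ is flat, and its fibres are the Remmert reductions of the $Y_f$.

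By (2.2) the divisor $-\mathcal E_k$ is $\pi$-ample near $0$. So the contracted curves are exactly the $E_f$, and they give the points $X(c^\flat)$. Where $z\ne0$, the chart $U_i$ is an open subset of the hypersurface (3). Its singular points in the fibre over $f$ are $X_{i-1}=X_{i+1}=0$, $X_i=\alpha$, with $\alpha\neq0$ a root of $f_i$ of multiplicity $m\geq2$. They are of type $A_{m-1}$ and lie outside the overlaps. ∎

**(2.4)** The families $\mathcal Y_k$ have different central fibres, but their blow-downs fit together.

For a deformation $\mathcal V\to\Sigma$ of a normal surface germ $V$, let $\mathcal V^\circ$ be the sheaf-theoretic restriction of $\mathcal O_{\mathcal V}$ to $V\setminus0$. Every section of $\mathcal V^\circ$ on a punctured neighbourhood comes from a unique element of $\mathcal O_{\mathcal V,0}$. Indeed, $V$ is Cohen–Macaulay, so $\mathcal O_{\mathcal V}$ is finite and free over $\mathcal O_{\mathbb C^2\times\Sigma}$, and the claim is Hartogs' theorem with parameters. Consequently *an isomorphism between the sheaves $\mathcal V^\circ$ of two deformations extends uniquely to the deformations.*

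Now restrict the structure sheaf of $D\times\mathbb A$ to $D\times0$. Put $X_0=\lambda_0\chi^{A_0}$ and $X_1=\lambda_1\chi^{A_1}$, with $\lambda_i$ as in (2.2) for $c=a$. The recurrence (3) defines invertible sections $X_i$ for all $i\in\mathbb Z$, which reduce to $\bar X_i=\lambda_i\chi^{A_i}$ at the origin of $\mathbb A$. Any two consecutive ones are relative local coordinates. The shift $X_i\mapsto X_{i+n}$ is an automorphism covering $\gamma$. So the sheaf descends to a sheaf $\mathcal W$ of flat $\mathcal O_{\mathbb A,0}$-algebras on $X\setminus0$. Matching functions of the same name gives
$$\mathcal X_k^\circ=\mathcal W\otimes\mathcal O_{B_k}.$$

Suppose that deformations over two subspaces $B',B''\subset\mathbb A$ are both given on $X\setminus0$ by $\mathcal W$. Their restrictions to $B'\cap B''$ are then canonically isomorphic. Glue them along this closed subspace. The result is flat over $B'\cup B''$ and restricts to the two given deformations, by patching of flat modules [Fe, 2.2]. It is again given by $\mathcal W$ on $X\setminus0$. By induction the $\mathcal X_k$ glue to a deformation $\mathcal X_B\to B$, and this deformation satisfies part ii) of the Theorem.

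**(2.5) Proposition.** *A map $\beta\colon B\to S$ inducing $\mathcal X_B$ is a closed embedding.*

*Proof.* It suffices to show that $\mathcal W$ is non-trivial to first order along every non-zero tangent vector of $\mathbb A$. I use Fourier expansions, as is done for $T^1$ in [Be].

Write the tangent vector as $f_i=T^{a_i}(1+\delta g_i(T))$ with $\delta^2=0$. Here $g_i$ is a polynomial in $T^{-1}$ without constant term. A trivialisation gives $X_i=\bar X_i(1+\delta h_i)$, with $h_i$ holomorphic on an invariant Reinhardt domain $D'\subset D$, such that
$$h_{i-1}+h_{i+1}-a_ih_i=g_i(\bar X_i),\qquad h_{i+n}=\gamma h_i .$$
Expand $h_i=\sum h_i(\mu)\chi^\mu$.

Suppose that $T^{-m}$ occurs in $g_i$, and put $\mu=-mA_i$. No two $A_l$ are proportional. So the sequence $l\mapsto h_l(\mu)$ satisfies the homogeneous recurrence at each $l\ne i$ and fails it at $l=i$. Hence there are complex linear forms $\ell_\pm$ on $M$, not both zero, with $h_l(\mu)=\ell_+(A_l)$ for $l\ge i$ and $h_l(\mu)=\ell_-(A_l)$ for $l\le i$. By symmetry assume $\ell_+\ne0$. For large $j$ one gets
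$$h_0(\gamma^{-j}\mu)=\ell_+(\gamma^jA_0),\qquad h_1(\gamma^{-j}\mu)=\ell_+(\gamma^jA_1).$$
The larger of these two absolute values decays at most exponentially in $j$.

On the other hand, at a point $x\in D'$ with $\xi=-\log|x|\in C$,
$$|\chi^{\gamma^{-j}\mu}(x)|=\exp\bigl(m\langle\gamma^{-j}A_i,\xi\rangle\bigr),$$
and the exponent itself grows exponentially. So the terms of one of the series $h_0$, $h_1$ are unbounded at $x$, a contradiction. ∎

## 3. Completeness

**(3.1)** By the previous Section $\beta(B)\subset S^e$. If the two differ, some arc $\varphi\colon(\Delta,0)\to S^e$ is not contained in $\beta(B)$. The versal deformation is algebraic [El 1], and so is the locus of non-rational singularities in its fibres [El 2]. By Artin approximation I may replace $\varphi$ by an algebraic arc in $S^e$ which agrees with it to high order, and which therefore still leaves $\beta(B)$.

So it suffices to prove that every algebraic arc $\varphi$ in $S^e$ lies in some $\beta(B_k)$. Let $\mathcal X\to\Delta$ be the induced family, with parameter $t$. Its total space is a normal Gorenstein threefold germ. It is not canonical, because the general fibre has a non-rational point.

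Let $\pi\colon\mathcal Y\to\mathcal X$ be the relative canonical model of a resolution. Then $\mathcal Y$ has canonical singularities and $K_{\mathcal Y}$ is $\pi$-ample. Write $K_{\mathcal Y}=\pi^*K_{\mathcal X}-\mathcal E$, with $\mathcal E$ an integral exceptional divisor. I use three standard facts from [K–M]: canonical singularities are Cohen–Macaulay, their index one covers are canonical, and a canonical threefold is Gorenstein outside a finite set.

**(3.2) Proposition.** *The central fibre of $(\mathcal Y,\mathcal E)$ is $(Y_k,E)$ for a parabolic $k\le a$. At each node of $E$, the index one cover of $\mathcal Y$ is a deformation of the index one cover of $Y_k$.*

*Proof.* As $-\mathcal E$ is $\pi$-ample, $\mathcal E$ is effective by the negativity lemma, and its support contains every contracted curve. It is non-zero because $\mathcal X$ is not canonical.

The cusp is log canonical, so the pair $(\mathcal X,X)$ is log canonical by inversion of adjunction [Ka]. Hence $(\mathcal Y,\mathcal E+Y)$ is log canonical, where $Y=\pi^*X$. In particular $\mathcal E+Y$ is reduced. So $Y$ contains no exceptional divisor. It is a modification of $X$, isomorphic to $X$ outside the curve $E=\mathcal E\cap Y$.

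Take a general surface slice through a general point of a component of $E$. It is log canonical with the boundary cut out by $Y$ and $\mathcal E$. Suppose it is singular at that point. A curve on its minimal resolution has discrepancy at most $0$ before the boundary is added. The Cartier divisor $Y$ lowers this by at least $1$, and $\mathcal E$ lowers it further, which is impossible. So the slice is smooth, and $Y$ and $\mathcal E$ cross normally there.

Being Cohen–Macaulay, $Y$ is therefore normal. Adjunction gives $K_Y+E=\pi^*K_X$. By (1.1) the surface $Y$ is toroidal, and $-E$ is ample on it.

Let $P$ be a node of $E$, belonging to a cone of height $\rho$ and length $m$. Let $\widehat{\mathcal Y}$ be the index one cover of $\mathcal Y$ at $P$. It is étale outside $P$, and the inverse image of $\mathcal E$ is Cartier on it. Its central fibre is Cohen–Macaulay with at most an isolated singularity, hence normal. This fibre is therefore the index one cover of $Y$. That is the toric surface $xy=z^m$, on which $E$ is given by $z=0$, and the covering group has order $\rho$ and acts faithfully on $z$.

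Lift $x,y,z$ to eigenfunctions on $\widehat{\mathcal Y}$. Then $\widehat{\mathcal Y}$ is a hypersurface $F(x,y,z,t)=0$, where $F$ has the character of $z^m$. If $\rho$ did not divide $m$, then $F(0,0,0,t)=0$, so $\widehat{\mathcal Y}$ would contain a curve of fixed points. Thus $\rho$ divides $m$, and (1.5) applies. ∎

**(3.3) Proposition.** *With $k$ as in (3.2), the arc $\varphi$ lies in $\beta(B_k)$.*

*Proof.* Let $\Delta_q=\operatorname{Spec}\mathbb C[t]/(t^{q+1})$. By induction on $q$ I construct a map $\psi\colon\Delta_q\to B_k$ and an isomorphism of deformations
$$\alpha\colon(\mathcal Y,\mathcal E)|_{\Delta_q}\longrightarrow\psi^*(\mathcal Y_k,\mathcal E_k)$$
with two properties:

a) $\beta\psi=\varphi$ on $\Delta_q$;

b) over $X\setminus0$, the map $\alpha$ is the identification $\mathcal X|_{\Delta_q}=\psi^*\mathcal X_B$ resulting from a).

The case $q=0$ is (3.2). For the induction step, extend $\psi$ arbitrarily to $\Delta_{q+1}$.

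*At the nodes.* The nodes of $E$ correspond to the $i\in\mathbb Z/n$ with $e_i=a_i-k_i>0$. At such a node $\alpha$ lifts equivariantly to the two cyclic covers. Away from the node this holds because the covers are étale, and the lift extends over the node by (2.4).

Use this lift to transport the coordinates $x,y,z$ of (2.1) to $\widehat{\mathcal Y}|_{\Delta_q}$. Extend them to eigenfunctions over $\Delta_{q+1}$ in such a way that $z$ still defines the inverse image of $\mathcal E$. By flatness the equation becomes
$$xy=\varepsilon p_i(z^{r_i})+t^{q+1}G,$$
where $p_i$ is given by $\psi$ and $G$ is invariant. Modulo $xy-\varepsilon z^{e_ir_i}$ one can write
$$G=xG_1+yG_2+\varepsilon G_0(z^{r_i}),\qquad\deg G_0<e_i,$$
with invariant summands. Replace $x$ by $x-t^{q+1}G_2$ and $y$ by $y-t^{q+1}G_1$. Change $\psi$ by adding $t^{q+1}G_0$ to $p_i$. Now $\alpha$ extends over $\Delta_{q+1}$ near this node. The changes of $\psi$ at different nodes are independent.

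*Globally.* At all other points $Y_k$ and $E$ are smooth, so $\alpha$ extends locally there too. The local extensions differ by a cocycle with values in $\Theta_{Y_k}(-\log E)$. By (1.2) they can be corrected to a global extension of $\alpha$.

*On the cusp.* By (2.4) this extension induces an isomorphism $\mathcal X|_{\Delta_{q+1}}\cong\psi^*\mathcal X_B$. By b), it restricts to the given identification over $\Delta_q$. The maps $\varphi$ and $\beta\psi$ agree on $\Delta_q$, so they differ by a tangent vector of $S$. Its class in $T^1_X$ is the difference of the two liftings, which has just been shown to vanish. As $S$ is semi-universal, a) holds on $\Delta_{q+1}$.

The induced isomorphism and the identification from a) now differ by $t^{q+1}\theta$, with $\theta$ a vector field on $X$. By (1.2) it lifts to a logarithmic field on $Y_k$. Correcting $\alpha$ by this field gives b) and completes the induction.

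The ideal of $\beta(B_k)$ therefore vanishes on $\varphi$ to every order. ∎

This finishes the proof of the Theorem.

## 4. Adjacencies and components

From now on I identify $B$ with $S^e$.

**(4.1) Corollary.** *The configurations adjacent to $X(a)$ that contain a non-rational singularity are precisely the following. Choose a cycle $c\le a$ which blows down to a cycle $c^\flat$ with all entries at least $2$, and choose a partition $a_i-c_i=\sum_jm_{ij}$ for each $i$. The configuration is*
$$X(c^\flat)+\sum_{i,j}A_{m_{ij}-1}.$$
*Here $A_0$ is omitted, and simple elliptic singularities are distinguished only by their degree. In particular no singularity of type $D$ or $E$ occurs together with a non-rational one.*

*Proof.* The cycles in the statement are those which dominate a parabolic cycle. One direction is (1.3). For the other, apply to $(2,\dots,2)\le c^\flat$ the blow-ups which lead from $c^\flat$ to $c$. Necessity now follows from the Theorem. The configuration is realised by $f_i=T^{c_i}\prod_j(T-jt)^{m_{ij}}$, with $j=1,2,\dots$. ∎

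The configurations consisting only of rational double points are given in [E–F]. So all adjacencies of cusps are now known.

**(4.2) Corollary.** *i) The irreducible components of $S$ which are not smoothing components are the $B_k$ with $k\le a$ parabolic of degree $d\ge10$. With its reduced structure such a component is smooth of dimension $d+\sum(a_i-3)$, and $S$ is non-reduced along it.*

*ii) The singular locus of $S$ is the union of the $B_k$ of degree $d\ge6$.*

*iii) If $X$ is not smoothable, then $S_{\rm red}\cong B$.*

*Proof.* By openness of versality, the germ of $S$ at any point is, up to a smooth factor, the product of the base spaces of the singularities of the fibre. I use the following facts about a simple elliptic singularity of degree $d$ (see [Pi], [Mé], [St 2]). It is smoothable if and only if $d\le9$. Its base space is singular for $d\ge6$. For $d\geq10$ that space has dimension $1$ and embedding dimension $d+1$.

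A component not contained in $S^e$ has fibres with only rational double points, so it is a smoothing component. This gives iii). Every other component is some $B_k$, and by (1.3) no $B_k$ contains another.

The general fibre over $B_k$ has a single singularity, which is simple elliptic of degree $d$. If $d\le9$, then $B_k$ lies in a smoothing component. If $d\ge10$, it lies in none, so it is itself a component. At its general point the embedding dimension of $S$ then exceeds the dimension by $d$. Finally, $\dim B_k=\sum(a_i-k_i)$, which equals $d+\sum(a_i-3)$ by (1.3). This proves i).

For ii), the $B_k$ with $d\geq6$ lie in the singular locus because their general points do. Conversely, Gorenstein singularities of codimension at most $3$ are unobstructed. So a singular point of $S$ is a point $f\in B$ for which $c^\flat$ has length $d\ge6$. The argument of (4.1) gives a parabolic $k\le c$ of degree $d$, and $f\in B_k$. ∎

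**(4.3) Proposition.** *There are $\binom{2n-d-1}{n-1}$ parabolic cycles of length $n$ and degree $d$. A cusp of multiplicity $n\geq10$ has at most $\binom{2n-10}{n}$ non-smoothing components, with equality if all $a_i\ge n-8$.*

*Proof.* Blowing up inserts the sum of two adjacent weights, so the $d$ original entries are those of weight $1$. If two consecutive ones end at distance $g$, the possible weights between them correspond to the triangulations of a $(g+1)$-gon, each blow-up adding a triangle. The generating function in $g$ satisfies $F=x+F^2$. Counting cycles with a marked original entry and using Lagrange inversion gives
$$\frac nd\,[x^n]F^d=\binom{2n-d-1}{n-1}.$$
The sum over $10\le d\le n$ is $\binom{2n-10}{n}$. For $d\ge10$ each of the $n-d$ blow-ups raises an entry by at most one, so $k_i\le n-8$. ∎

**(4.4)** *Example*: $n=2$. The parabolic cycles are $(2,2)$, $(1,4)$ and $(4,1)$. The cusp $T_{2,p,q}$ has $a=(p-2,q-2)$. For $q\geq7$ the cycle $c=(1,4)$ gives the adjacency to $\widetilde E_8+A_{p-4}+A_{q-7}$. This agrees with Looijenga's description by subdiagrams [Lo].

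**(4.5)** *Example*: $a=(3,\dots,3)$, $n\geq3$. No original entry may be raised twice. So a parabolic $k\le a$ consists of twos and $j$ disjoint blocks $(3,1,3)$. There are $\frac n{n-2j}\binom{n-2j}j$ such cycles. The space $B_k$ has degree and dimension $n-j$, and it is a component of $S$ exactly when $j\le n-10$.

**(4.6)** *Example*: $a=(3,2,3,2,2,\dots,2)$, $n\ge12$. A smoothing component would have dimension $10+\sum(a_i-3)=12-n$ (see [Wa 2], [P–S]), so there is none. The only parabolic cycles below $a$ are $(2,\dots,2)$ and $(3,1,3,2,\dots,2)$. Take
$$f_1=T^3+u_1T^2,\qquad f_2=T^2+u_2T,\qquad f_3=T^3+u_3T^2,$$
and $f_i=T^2$ for the other $i$. The reduced base space is $u_1u_2=u_2u_3=0$, the union of a plane and a line. The general fibre has a simple elliptic singularity of degree $n$ over the plane and of degree $n-1$ over the line.
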